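# Non-round Serrin domains diffeomorphic to a ball in $\mathbb S^d$, for every $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ we construct domains in the round sphere $\mathbb S^d$ that are diffeomorphic to a ball, are not geodesic balls, and carry a solution of Serrin's problem $-\Delta u=1$, with $u=0$ and $\partial_\nu u$ constant on the boundary. We do the same for extremal domains of the first Dirichlet eigenvalue and for a large class of semilinear equations. Together with a theorem of Espinar and Mazet, this shows that contractibility forces a Serrin domain, or an extremal domain, to be round exactly when $d=2$. The domains are obtained by joining a geodesic ball to a tangent solid tube along a sphere of codimension two.

## 1. Introduction

We study smooth domains $\Omega\subset\mathbb S^d$ on which one can solve
$$
\Delta u+f(u)=0,\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad \partial_\nu u=\text{const}\ \text{ on }\partial\Omega. \tag{1}
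$$
If $f\equiv1$, then $\Omega$ is called a *Serrin domain*. If $f(u)=\lambda_1(\Omega)u$, it is called an *extremal domain*. Extremal domains are the critical points of the first Dirichlet eigenvalue under a volume constraint.

### Previous results

Serrin [Se] proved that a bounded Euclidean domain on which (1) is solvable is a ball. Kumaresan and Prajapat [KP] extended this to hyperbolic space and to domains inside a hemisphere. On the whole sphere there are many Serrin and extremal domains with nontrivial topology [Sh, FMW1, BS, HKM, FTZ]. Kitano [Ki] recently proved that stable extremal domains are geodesic balls.

The natural remaining question is whether a *contractible* domain must be round. Two main results are known.

* Espinar and Mazet [EM] proved that it must be if $d=2$ and $f\in C^1$ satisfies $f(t)>0$ and $f(t)\ge tf'(t)$ for $t>0$. This covers Serrin domains and extremal domains. It is the analogue of Hopf's theorem on constant mean curvature spheres.
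* Ruiz, Sicbaldi and Wu [RSW] found non-round contractible domains in all dimensions for $f(u)=(u^p-u)/\varepsilon$, with $p>1$ subcritical and suitable small $\varepsilon$. These bifurcate from geodesic balls. For sign-changing solutions on $\mathbb S^2$, see also [CF].

For Serrin's own equation and for the first eigenvalue, geodesic balls are nondegenerate modulo isometries, so bifurcation from balls is not available. These two classical problems remained open in every dimension $d\ge3$. Bisterzo and Sakaguchi [BS, Question 5] ask explicitly whether every Serrin domain of $\mathbb S^d$ with connected and simply connected boundary is a geodesic ball.

### New results

Write points of $\mathbb S^d$ as $p=(p',p_d,p_{d+1})$ with $p'\in\mathbb R^{d-1}$. For radii in $(0,\pi/2)$ put
$$
B_R=\{p_{d+1}>\cos R\},\qquad T_r=\{p_d^2+p_{d+1}^2<\sin^2 r\}.
$$
These are the ball about the north pole and the tube about the great sphere $\Sigma=\{p_d=p_{d+1}=0\}$. Both are invariant under the group $G=O(d-1)\times O(1)$ acting on $(p',p_d)$. The domains $B_{\pi/2-r}$ and $T_r$ are disjoint, and they are tangent along the $(d-2)$-sphere $\{p_d=0,\ p_{d+1}=\sin r\}$.

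By domain monotonicity there is a unique $r_*$ with
$$
\lambda_1(T_{r_*})=\lambda_1(B_{\pi/2-r_*})=:\Lambda_d .
$$

**Theorem 1.** *Let $d\ge3$, and consider (1) in any one of the following cases:*

* **(a)** *$f\equiv1$;*
* **(b)** *$f(u)=\lambda_1(\Omega)u$;*
* **(c)** *$f\in C^\infty([0,\infty))$ is any fixed function such that $f(t)/t$ is strictly decreasing on $(0,\infty)$ and takes the value $\Lambda_d$.*

*Then there is a continuous family $(\Omega_a)_{0<a<a_0}$ of smooth $G$-invariant domains in $\mathbb S^d$ on which (1) is solvable, such that $\overline{\Omega}_a$ is diffeomorphic to a closed ball and $\Omega_a$ is not a geodesic ball.*

*The family contains uncountably many pairwise noncongruent domains. The boundaries are real analytic if $f$ is. As $a\to0$, the sets $\overline\Omega_a$ converge in Hausdorff distance to $\overline B_{\pi/2-r_0}\cup\overline T_{r_0}$, for some $r_0$ with $\tan^2r_0<2/(d-1)$.*

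Case (a) is contained in (c), and it answers the question of [BS] negatively. Combining (a) and (b) with [EM] settles the problem in all dimensions.

**Corollary 2.** *Let $d\ge2$. Every smooth contractible Serrin domain in $\mathbb S^d$ is a geodesic ball if and only if $d=2$. The same holds for extremal domains.*

We note three further consequences.

1. In $\mathbb S^3$ every immersed constant mean curvature sphere is round (Hopf's theorem; see [Ch]). The corresponding statement for boundaries of Serrin domains is false.
2. We will see that $\Lambda_d>2(d+1)$. Thus (c) includes the equation $\Delta u+du=-1$. It also includes the Allen–Cahn nonlinearity $\lambda(u-u^3)$ and the logistic nonlinearity $\lambda(u-u^2)$ for every $\lambda>\Lambda_d$.
3. For small $a$ our domains lie in a geodesic ball of radius $\frac\pi2+\arctan\sqrt{2/(d-1)}$. So the radius $\pi/2$ in [KP] cannot be increased by an amount independent of $d$, even for Serrin domains diffeomorphic to a ball.

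### Method

We choose $r_0$ so that the radial solutions on $B_{\pi/2-r_0}$ and $T_{r_0}$ have the same Neumann constant. We then open a thin neck along the sphere of tangency. The ball fills the hole of the tube, so the result is a topological ball.

The cross-section of the neck is the planar "double hairpin" of Hauswirth, Hélein and Pacard [HHP]. It has no counterpart among minimal curves in the plane, which explains why the analogy with Hopf's theorem fails.

The hairpin was previously used as a neck by Dávila, del Pino, Musso and Wheeler [DPMW], to construct planar overhanging water waves. Encoding both the domain and the solution in one unknown function is a version of the "good unknown" device, used for overdetermined problems in [FMW2]. Proving uniform linear estimates by blow-up is standard in gluing theory.

## 2. The gluing theorem

Let $F(s,t)$ be smooth for $s$ near $s_0$ and $t\in\mathbb R$. Consider
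$$
\Delta u+F(s,u)=0,\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad|\nabla u|=1\ \text{ on }\partial\Omega. \tag{$P_s$}
$$
A function on a ball or a tube is called *radial* if it depends only on the distance to the north pole or to $\Sigma$, respectively.

**Theorem 3.** *Let $d\ge3$. Suppose that $(P_s)$ has radial solutions $u_s^\pm$ on $D_s^+=B_{R_+(s)}$ and $D_s^-=T_{R_-(s)}$, with radii and solutions depending smoothly on $s$. Assume:*

* **(H1)** *The gap $\gamma(s)=\frac\pi2-R_+(s)-R_-(s)$ satisfies $\gamma(s_0)=0$ and $\gamma'(s_0)\ne0$.*
* **(H2)** *For both pairs $(D,u)=(D_{s_0}^\pm,u_{s_0}^\pm)$, the only smooth $G$-invariant solution of*
$$
\Delta\psi+F_t(s_0,u)\psi=0\ \text{ in }D,\qquad \partial_\nu\psi+u_{\nu\nu}\psi=0\ \text{ on }\partial D \tag{2}
$$
*is zero.*

*Then for small $a>0$ there are smooth $G$-invariant domains $\Omega_a$ on which $(P_s)$ is solvable for some $s=s_0+O(\sqrt a)$. Their closures are diffeomorphic to a closed ball and converge in Hausdorff distance to $\overline D{}^+_{s_0}\cup\overline D{}^-_{s_0}$. The boundaries depend continuously on $a$ in the $C^2$ topology, and their maximal curvature tends to infinity as $a\to0$. They are analytic if $F$ is analytic in $t$.*

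Section 3 deduces Theorem 1 from Theorem 3. Sections 4 and 5 prove Theorem 3.

## 3. The ball and the tube

Let $D_R$ denote either $B_R$ or $T_R$, and let $\tau\in[0,R]$ be the radial variable. On radial functions $\Delta u=A^{-1}(Au')'$. The weight $A$ and the function $K=-(A'/A)'$ are
$$
\text{ball: } A=\sin^{d-1}\tau,\quad K=\frac{d-1}{\sin^2\tau};\qquad
\text{tube: } A=\sin\tau\cos^{d-2}\tau,\quad K=\frac1{\sin^2\tau}+\frac{d-2}{\cos^2\tau}.
$$
If $u$ is a radial solution of $\Delta u+f(u)=0$, then $w=-u'$ satisfies $(Aw')'+A(f'(u)-K)w=0$. Hence every $\varphi\in C^1[0,R]$ that solves $(A\varphi')'+A(f'(u)-P)\varphi=0$, for a potential $P(\tau)$, satisfies
$$
A(R)\big(w(R)\varphi'(R)+u''(R)\varphi(R)\big)=\int_0^RA\,(P-K)\,w\varphi\,d\tau. \tag{3}
$$

### 3.1. Matching the Neumann constants

Assume (c), and extend $f$ smoothly to $\mathbb R$. Put $q(t)=f(t)/t$, with limits $q_0$ at $0$ and $q_\infty$ at $\infty$. Then $q_\infty<\Lambda_d<q_0$ and $f(0)\ge0$. Part (i) of the next lemma is classical; compare [BO].

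**Lemma 4.**

1. *The Dirichlet problem $\Delta u+f(u)=0$ in $D_R$, $u=0$ on $\partial D_R$, has a positive solution if and only if $q_\infty<\lambda_1(D_R)<q_0$. This solution lies above every nonnegative Lipschitz weak subsolution vanishing on $\partial D_R$. It is unique and radial, and $u'<0$ on $(0,R]$.*
2. *The first Dirichlet eigenvalue of $-\Delta-f'(u)$ is positive. The solution depends smoothly on $R$, and $c(R)=-u'(R)$ satisfies $c'(R)>0$.*
3. *At the left endpoint of the interval of radii for which $u$ exists, $c\to0$. If the right endpoint is less than $\pi/2$, then $c\to\infty$ there.*

*Proof.* (i) Let $e>0$ be the first eigenfunction. Necessity follows from $\int(q(u)-\lambda_1)ue=0$.

For existence, $\varepsilon e$ is a subsolution for small $\varepsilon$. Choose $\mu\in(\max(q_\infty,0),\lambda_1)$ and $C>0$ with $f(t)\le\mu t+C$ for $t\geq0$. The Dirichlet solution of $-\Delta v=\mu v+C$ is then a supersolution, and it lies above $\varepsilon e$ for small $\varepsilon$.

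Let $u$ be a positive solution and $v$ a subsolution as in the statement. By Hopf's lemma, $\theta=\sup v/u$ is finite. If $\theta>1$, then for large $C$ we have, weakly,
$$
(-\Delta+C)(\theta u-v)\ge\theta f(u)-f(\theta u)>0.
$$
So $\theta u-v$ is at least a positive multiple of the distance to the boundary. This contradicts the definition of $\theta$.

The comparison gives uniqueness, and hence radial symmetry. Applied to extensions by zero, it also shows that $u$ increases with $R$. The strong maximum principle gives $f(\max u)>0$. Thus $f(u)>0$ in $D_R$, and $u'<0$ on $(0,R]$.

(ii) We have $(-\Delta-f'(u))u=-u^2q'(u)\ge0$, and this is not identically zero. Testing with the first eigenfunction of $-\Delta-f'(u)$ shows that its eigenvalue is positive. Smooth dependence follows from the implicit function theorem.

The function $\varphi=\partial_Ru$ solves the linearized equation and has $\varphi(R)=c$, so it is positive. Also $c'=-\varphi'(R)-u''(R)$. Now (3) with $P=0$ gives $A(R)cc'=\int AKw\varphi>0$.

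(iii) Near the left endpoint $R_0$ the solutions are uniformly bounded. If $R_0=0$, then $c=A(R)^{-1}\int_0^RAf(u)=O(R)$. If $R_0>0$, the solutions converge in $C^1$ to a nonnegative solution on $D_{R_0}$. This limit vanishes by (i) and the strong maximum principle.

At a right endpoint $R_1<\pi/2$ we have $\lambda_1(D_{R_1})=q_\infty$. Then $\max u\to\infty$, since otherwise the limit would be a positive solution on $D_{R_1}$. Therefore $u/\max u$ converges in $C^1$ to a first eigenfunction of $D_{R_1}$, and $c\to\infty$. ∎

Write $c_B$ and $c_T$ for the function $c$ on balls and on tubes. The ratio $c_T(r)/c_B(\frac\pi2-r)$ is defined on an open interval containing $r_*$. By Lemma 4 it increases from $0$ to $\infty$ on that interval. In case (c) we define $r_0$ by
$$
c_T(r_0)=c_B(\tfrac\pi2-r_0). \tag{4}
$$
In case (b) we put $r_0=r_*$.

### 3.2. The matching tube is thin

Tubes can be degenerate at certain radii, so we need to locate $r_0$. The following bound does not depend on $f$.

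**Lemma 5.** *In cases (b) and (c), $\tan^2r_0<2/(d-1)$.*

*Proof.* Define $r_1<r_2$ by $\tan^2r_1=1/d$ and $\tan^2r_2=2/(d-1)$. Then $r_1\le\pi/6$ and $r_2\le\pi/4$. The spherical harmonics
$$
e_B=p_{d+1}^2-\frac1{d+1},\qquad e_T=\frac2{d+1}-p_d^2-p_{d+1}^2
$$
are first eigenfunctions of $B=B_{\pi/2-r_1}$ and $T=T_{r_2}$, with the same eigenvalue $\lambda=2(d+1)$. Hence $\lambda_1(T_{r_2})<\lambda_1(B_{\pi/2-r_2})$. This gives $r_*<r_2$, which is case (b). It also gives $\Lambda_d>2(d+1)$.

In case (c), suppose that $r_0\ge r_2$. Then
$$
q_\infty<\lambda_1(T_{r_0})\le\lambda<\lambda_1(B_{\pi/2-r_0})<q_0,
$$
so positive solutions exist on $B$ and on $T$. We will show that
$$
c_T(r_2)\ge c_B(\tfrac\pi2-r_1). \tag{5}
$$
Since $c_B$ and $c_T$ are strictly increasing, this contradicts (4).

In this proof, use the distance $x$ to the boundary as the variable on both domains. The radial Laplacians are $L_B=\partial_x^2-h_B\partial_x$ and $L_T=\partial_x^2-h_T\partial_x$, where
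$$
h_B=(d-1)\tan(r_1+x),\qquad h_T=\cot(r_2-x)-(d-2)\tan(r_2-x).
$$
Moreover $e_B=\sin x\sin(2r_1+x)$ and $e_T=\sin x\sin(2r_2-x)$. Since $r_1+r_2<\pi/2$, we have $e_B'>0$ on $[0,r_2]$. On this interval put $k=\kappa\,e_T/e_B$, with $\kappa>0$ chosen so that $k(0)=1$. Then
$$
k'=-\kappa\frac{\sin(2r_1+2r_2)}{\sin^2(2r_1+x)}<0,\qquad L_Tk=|k'|\,j,\qquad j:=2\cot(2r_1+x)+h_T .
$$
In particular $0<k\le1$. We have
$$
j(0)=\frac{d-1}{\sqrt d}-\frac{d-3}{\sqrt{2(d-1)}}>0.
$$
Since $2r_1\le2r_1+x\le\pi-2r_1$, we also have
$$
j'=\frac1{\sin^2(r_2-x)}+\frac{d-2}{\cos^2(r_2-x)}-\frac2{\sin^2(2r_1+x)}
\ge\frac{d+1}2+d-2-\frac{(d+1)^2}{2d}>0 .
$$
Thus $L_Tk>0$.

For any function $v(x)$,
$$
L_T(kv)=kL_Bv+\big[2k'+(h_B-h_T)k\big]v'+vL_Tk .
$$
Taking $v=e_B$ shows that the bracket equals $-(e_B/e_B')L_Tk$. Therefore
$$
L_T(kv)=kL_Bv+\frac{L_Tk}{e_B'}\,(ve_B'-e_Bv'). \tag{6}
$$

Now let $v$ be the positive solution on $B$. The function $J=\cos^{d-1}(r_1+x)\,(ve_B'-e_Bv')$ vanishes at $x=0$ and at $x=\frac\pi2-r_1$, and
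$$
J'=\cos^{d-1}(r_1+x)\,v\,e_B\,(q(v)-\lambda).
$$
Since $q(v(x))$ is decreasing, $J'$ is first positive and then negative. Hence $J\ge0$, and (6) gives
$$
L_T(kv)\ge-kf(v)\ge-f(kv).
$$
The function $kv$ is Lipschitz on $T$ and smooth away from $\Sigma$, which has codimension two. It is therefore a weak subsolution on $T$. By Lemma 4(i) it lies below the solution on $T$. As $(kv)'(0)=v'(0)$, this proves (5). ∎

### 3.3. Proof of Theorem 1 from Theorem 3

In case (c), take $F(s,t)=f(st)/s$, and let $s_0$ be the common value in (4). Let $R_+$ and $R_-$ be the inverse functions of $c_B$ and $c_T$. Let $u_s^\pm$ be the corresponding solutions divided by $s$. Then $R_\pm'>0$ by Lemma 4, so (H1) holds. If $u$ solves $(P_s)$, then $su$ solves (1) with the given $f$.

In case (b), take $F(s,t)=st$ and $s_0=\Lambda_d$. Define $R_\pm(s)$ by $\lambda_1(D_s^\pm)=s$, and let $u_s^\pm$ be the first eigenfunctions with unit boundary gradient. Hadamard's formula gives $R_\pm'<0$, so (H1) holds. A solution of $(P_s)$ is a positive eigenfunction, so $s=\lambda_1(\Omega)$.

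We now check (H2) in both cases. Let $\psi$ be a $G$-invariant solution of (2). On the ball, expand $\psi$ in spherical harmonics of degree $\ell$ on $\mathbb S^{d-1}$. The degree $\ell=1$ does not occur, because $G$ contains the map $(p',p_d)\mapsto-(p',p_d)$. On the tube, $\psi$ depends only on $(p_d,p_{d+1})$, and we expand it in Fourier modes of order $\ell$ in the polar angle of that plane.

Each coefficient $\varphi(\tau)$ satisfies (3) with left side zero, where
$$
P=\frac{\ell(\ell+d-2)}{\sin^2\tau}\ \text{ on the ball},\qquad P=\frac{\ell^2}{\sin^2\tau}\ \text{ on the tube}.
$$
The first Dirichlet eigenvalue of $-\Delta-F_t(s_0,u)$ on $D$ is nonnegative, so it is positive on every smaller concentric domain. Hence a nonzero $\varphi$ has no zero in $(0,R)$. Also $w>0$ there.

On the ball, $P-K$ has a strict sign for every $\ell\ne1$. On the tube, $P-K<0$ for $\ell=0,1$, because $d\ge3$. For $\ell\ge2$, Lemma 5 gives
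$$
P-K\ge\frac{3-(d-2)\tan^2\tau}{\sin^2\tau}>0.
$$
In every case (3) forces $\varphi=0$. This proves (H2), and Theorem 3 applies.

The Hausdorff limit of $\overline\Omega_a$ is not a closed geodesic ball, so $\Omega_a$ is not a geodesic ball for small $a$. The maximal boundary curvature is continuous and unbounded in $a$, so uncountably many congruence classes occur. ∎

*Example.* For $f\equiv1$ on $\mathbb S^3$ we have $c_T(r)=\frac12\tan r$ and $c_B(R)=(R-\sin R\cos R)/(2\sin^2R)$. The limit configuration consists of the ball whose radius solves $R=\sin2R$, so that $R\approx0.948$, and the solid torus of radius $\pi/2-R$.

## 4. The hairpin

We identify $\mathbb R^2$ with $\mathbb C$ and write $z=x+iy$. We write $v=O_*(\beta)$ if $|z|^k|D^kv|\le C_k\beta$ for every $k\ge0$.

By [HHP], the map $z=\omega+\sinh\omega$ is a conformal diffeomorphism from the strip $|\operatorname{Im}\omega|<\pi/2$ onto
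$$
\mathcal H=\{|y|<\tfrac\pi2+\cosh x\}.
$$
The function $H(z)=\operatorname{Re}\cosh\omega$ is positive and harmonic in $\mathcal H$, and it is even in $x$ and in $y$. It satisfies $H=0$ and $|\nabla H|=1$ on $\partial\mathcal H$.

We need the behaviour of $H$ at infinity. The equation $z=\omega+\sinh\omega$ can be written as $\omega=\operatorname{Log}(2z-2\omega+e^{-\omega})$. For $|\arg z|<3\pi/4$ and $|z|$ large, the right side is a contraction of the disc $|\omega-\operatorname{Log}2z|\le1$. Its fixed point $\omega(z)=\operatorname{Log}2z+o(1)$ is holomorphic, and it extends the inverse map from the right end of $\mathcal H$.

Now use $\cosh\omega=z-\omega+e^{-\omega}$, Cauchy's estimates, and reflection in $x$. For large $L$, the restrictions of $H$ to the two ends extend to harmonic functions
$$
H^\pm=\pm x-\log|z|+O_*(1)\qquad\text{on }\{\pm x\ge0,\ |z|\ge L\}. \tag{7}
$$
Since $\pm\partial_xH^\pm>0$ there, $H^\pm$ is positive exactly at the points of $\mathcal H$.

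**Lemma 6.** *Let $\varphi\in C^1(\overline{\mathcal H})$ be harmonic and even in $y$, with bounded gradient. Suppose that $\partial_\nu\varphi+H_{\nu\nu}\varphi=0$ on $\partial\mathcal H$ and that $\varphi(0)=\partial_x\varphi(0)=0$. Then $\varphi=0$.*

*Proof.* Write $\varphi=\operatorname{Re}\Psi$ with $\Psi$ holomorphic and $\Psi(0)=0$. Then $\Psi'(0)=0$, $\Psi'$ is bounded, $|\Psi|\le C|z|$, and $\Psi$ is real on the real axis.

Let $h=H_x-iH_y=\tanh(\omega/2)$. Its only zero is a simple zero at $0$. Moreover $|h|\to1$ at infinity, and $h'=dh/dz=(1+\cosh\omega)^{-2}=O(|z|^{-2})$. Hence
$$
Q=\Big(\frac\Psi h\Big)'=\frac{\Psi'}h-\frac{h'}{h^2}\Psi
$$
is bounded and holomorphic in $\mathcal H$, and continuous up to the boundary.

On $\partial\mathcal H$ the outer normal is $\nu=-\bar h=-1/h$, and $h'/h^2=(\sinh\omega)^{-2}$ is real. Therefore
$$
\partial_\nu\varphi=-\operatorname{Re}(\Psi'/h),\qquad H_{\nu\nu}=\operatorname{Re}(h'\nu^2)=h'/h^2 .
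$$
So the boundary condition says exactly that $\operatorname{Re}Q=0$ on $\partial\mathcal H$.

A bounded harmonic function on a strip with zero boundary values vanishes, so $Q$ is an imaginary constant. Since $Q$ is real on the real axis, $Q=0$. Thus $\Psi/h$ is constant, and its value at $0$ is zero. ∎

## 5. Proof of Theorem 3

Throughout, $a>0$ is small, and the positive constants $C$, $C_k$, $c_0$ do not depend on $a$. All functions and vector fields are $G$-invariant. We write $g$ for the round metric and $\Gamma=\partial D^+_{s_0}\cap\partial D^-_{s_0}$ for the sphere of tangency.

### 5.1. The approximate solution

By (H1) there is $s_a=s_0+O(a\log\frac1a)$ with
$$
\gamma(s_a)=\gamma_a:=a\log(1/a).
$$
In this subsection $R_\pm$, $D^\pm$ and $u^\pm$ are evaluated at $s_a$. Put $r_a=R_-+\gamma_a/2$. Near $\Gamma$ introduce the coordinate $z=x+iy$ by
$$
(|p'|,p_d,p_{d+1})=\big(\cos y\cos(r_a+x),\ \sin y,\ \cos y\sin(r_a+x)\big),\qquad|z|\le3\delta,
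$$
where $\delta$ is small and fixed. In this region invariant functions are functions of $z$ that are even in $y$. We have
$$
g=\cos^2y\,dx^2+dy^2+|p'|^2g_{\mathbb S^{d-2}},\qquad
\Delta=\frac{\partial_x^2}{\cos^2y}+\partial_y^2+\text{first order terms}, \tag{8}
$$
with uniformly smooth coefficients.

The domain $D^\pm$ is given by $\cos y\,\cos(R_\pm+\gamma_a/2\mp x)>\cos R_\pm$. Since $R_\pm(s_0)\in(0,\pi/2)$, this implies
$$
\pm x\ge\gamma_a/2+c_0y^2\qquad\text{on }\overline D{}^\pm\cap\{|z|\le3\delta\}. \tag{9}
$$
Extend $u^\pm$ slightly beyond $\partial D^\pm$ by the radial ODE. The extensions are negative there, and they are defined on all of $\{|z|\le3\delta\}$ if $\delta$ is small. At $z=\pm\gamma_a/2$ we have $u^\pm=0$ and $Du^\pm=(\pm1,0)$.

Fix a smooth cutoff $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. On $\{\pm x\ge0,\ La\le|z|\le3\delta\}$ put
$$
U^\pm=\chi\Big(\frac{|z|}{\sqrt a}\Big)\,aH^\pm\Big(\frac za\Big)+\Big(1-\chi\Big(\frac{|z|}{\sqrt a}\Big)\Big)u^\pm .
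$$
The gap was chosen so that $a\log(|z|/a)=\gamma_a/2+O_*(a)$ for $\sqrt a\le|z|\le2\sqrt a$. So (7) and Taylor's formula give
$$
U^\pm=\begin{cases}\pm x-a\log(|z|/a)+O_*(a),&La\le|z|\le2\sqrt a,\\[2pt]
\pm x-\gamma_a/2+O_*(|z|^2),&\sqrt a\le|z|\le3\delta.\end{cases} \tag{10}
$$
Take $L$ large and $\delta$ small. On each half-circle $|z|=\text{const}$, the function $U^\pm/|z|$ is then $C^1$-close to $\pm\cos(\arg z)$. By (9) and (10) it is negative at the two endpoints. Hence $\{U^\pm=0\}$ consists of two smooth arcs crossing the half-annulus.

Define a smooth domain $M_a\subset\mathbb S^d$ and a smooth function $U$ on $\overline M_a$ as follows.

* For $|z|\le\sqrt a$, they are $a\mathcal H$ and $aH(z/a)$.
* For $La\le|z|\le3\delta$, they are the two *sheets* $\{\pm x>0,\ U^\pm>0\}$ and the functions $U^\pm$.
* Outside $\{|z|<2\sqrt a\}$, they are $D^+\cup D^-$ and the functions $u^\pm$.

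These definitions agree on overlaps. We have $U>0$ in $M_a$ and $U=0$ on $\partial M_a$.

**The closure of $M_a$ is a ball.** The orbit space $\mathbb S^d/O(d-1)$ is a closed two-dimensional hemisphere. The tube projects to an interior disc, and the ball projects to a half-disc resting on the boundary. The domain $M_a$ projects to these two regions joined by one band.

Thus $\partial M_a$ projects to a single smooth embedded arc, which agrees with the projection of $\partial D^+$ near its two endpoints. By the two-dimensional Schoenflies theorem, some diffeomorphism of the hemisphere that is the identity near the boundary carries one arc to the other. It lifts to a diffeomorphism of $\mathbb S^d$ carrying $M_a$ to the ball $D^+$.

### 5.2. Uniform geometry

Let $\rho$ be a smooth positive function on $\mathbb S^d$ equal to $(a^2+|z|^2)^{1/2}$ for $|z|\le2\delta$. Elsewhere we take it uniformly smooth and bounded below.

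Suppose that $a_n\to0$ and $p_n\in\overline M_{a_n}$, and put $\rho_n=\rho(p_n)$. Along a subsequence one of three cases occurs.

* **(O)** $\rho_n$ is bounded below. Away from $\Gamma$, the pair $(M_{a_n},U)$ converges smoothly to $(D_{s_0}^\pm,u_{s_0}^\pm)$.
* **(N)** $\rho_n/a_n$ is bounded. In the variable $z/a_n$, the pair $(M_{a_n},U/a_n)$ equals $(\mathcal H,H)$ on any given compact set, for large $n$.
* **(I)** $\rho_n\to0$ and $\rho_n/a_n\to\infty$. In the variable $z/\rho_n$, each sheet with the function $U/\rho_n$ converges to the half-plane $\{\pm x>0\}$ with the function $\pm x$. By (10) the convergence is smooth on compact sets avoiding the origin.

In cases (N) and (I) the rescaled metrics converge to the flat metric. Invariant functions are independent of the limiting factor $\mathbb R^{d-2}$.

It follows that the manifolds with boundary $(\overline M_a,\rho^{-2}g)$ have uniformly bounded geometry. That is, they are covered by interior and boundary charts of fixed size in which the metric is uniformly smooth and nondegenerate. These charts are intrinsic and do not cross the gap between the sheets. The three cases also show that
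$$
|\nabla^kU|\le C_k\rho^{1-k},\qquad U\ge c_0\rho\ \text{ wherever }|\nabla U|\le\tfrac12 . \tag{11}
$$
The second bound holds because each limit function is positive in the interior and has unit gradient on the boundary.

Fix $\alpha\in(0,1)$. Let $\|v\|_{k,\mu}$ be the intrinsic $C^{k,\alpha}$ norm of $\rho^{-\mu}v$ for the metric $\rho^{-2}g$, on $\overline M_a$ or on $\partial M_a$. Define the following spaces of invariant functions:
$$
\mathcal X=\{(\varphi,b,\sigma)\in C^{2,\alpha}(\overline M_a)\times\mathbb R^2:\ \varphi=\partial_x\varphi=0\text{ at }z=0\},\qquad
\mathcal Y=C^{0,\alpha}(\overline M_a)\times C^{1,\alpha}(\partial M_a).
$$
Their norms are
$$
\|(\varphi,b,\sigma)\|=\|\varphi\|_{2,1}+|b|+|\sigma|,\qquad\|(v_1,v_2)\|=\|v_1\|_{0,-1}+\|v_2\|_{1,0}.
$$
In particular $\|\varphi\|_{2,1}$ controls $|\varphi|/\rho$, $|\nabla\varphi|$ and $\rho|\nabla^2\varphi|$.

### 5.3. The nonlinear problem

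Fix a smooth function $\eta$ on $[0,\infty)$ with $\eta(t)=1/t$ for $t\ge1/4$. Put
$$
V=-\eta(|\nabla U|^2)\nabla U,\qquad m=1+\langle V,\nabla U\rangle .
$$
Then $|\nabla^kV|+|\nabla^km|\le C_k\rho^{-k}$. The function $m$ vanishes where $|\nabla U|\ge1/2$, so (11) gives
$$
|m|\le CU/\rho. \tag{12}
$$

Let $Z=\zeta(|z|)\partial_x$, where $\zeta$ is a fixed cutoff equal to $1$ on $[0,2\delta]$ and supported in $[0,3\delta)$. Let $\Theta_b$ be the flow of $Z$ on $\mathbb S^d$. The parameter $b$ will move the neck.

For small $(\varphi,b,\sigma)\in\mathcal X$ define
$$
\Phi_0(p)=\exp_p\big(\varphi(p)V(p)\big),\qquad\Phi=\Theta_b\circ\Phi_0,\qquad\hat u=U+m\varphi,
$$
and
$$
E(\varphi,b,\sigma)=\Big(\Delta_{\Phi^*g}\hat u+F(s_a+\sigma,\hat u),\ \ \tfrac12\big(|d\hat u|^2_{\Phi^*g}-1\big)\big|_{\partial M_a}\Big)\in\mathcal Y .
$$
By (12), $\hat u$ is positive in $M_a$ and vanishes on $\partial M_a$ when $\|\varphi\|_{2,1}$ is small. So if $E=0$ and $\Phi$ is an embedding, then $\hat u\circ\Phi^{-1}$ solves $(P_{s_a+\sigma})$ on $\Phi(M_a)$.

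**Lemma 7.** *The map $E=(E_1,E_2)$ is smooth on a ball about $0$ in $\mathcal X$ whose radius is independent of $a$. On that ball $\|DE\|+\|D^2E\|\le C$. Moreover, for every $k$,*
$$
\|E_1(0)\|_{k,-1}+\|E_2(0)\|_{k,0}\le C_k\sqrt a. \tag{13}
$$

*Proof.* Fix $p\in\overline M_a$, and use normal coordinates $\xi$ at $p$ rescaled by $\rho(p)^{-1}$. Divide $U$ and $\varphi$ by $\rho(p)$, and call the results $\tilde U$ and $\tilde\varphi$.

In these coordinates $\tilde U$, $m$, the components of $V$ and the rescaled exponential map are uniformly smooth. In particular $\Phi_0$ is an immersion for small $\|\varphi\|_{2,1}$. Since $\Phi^*g=\Phi_0^*(\Theta_b^*g)$, the parameter $b$ enters only through the metric $\rho(p)^{-2}\Theta_b^*g$. Its coefficients are uniformly smooth in $(\xi,b)$.

Consequently $\rho(p)E_1$ is a uniformly smooth function of $(\xi,\tilde\varphi,D\tilde\varphi,D^2\tilde\varphi,b,\sigma)$. Likewise $E_2$ is a uniformly smooth function of $(\xi,\tilde\varphi,D\tilde\varphi,b,\sigma)$. The bounds on $DE$ and $D^2E$ follow from the usual estimates for compositions in Hölder spaces.

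The error $E(0)$ vanishes outside $\{|z|\le2\sqrt a\}$. For $|z|\le\sqrt a$, the function $U$ is harmonic in $z$ and has Euclidean gradient of length one on the boundary. For $\sqrt a\le|z|\le2\sqrt a$, we have $U=\pm x-\gamma_a/2+O_*(a)$. By (8) and (11), in both regions
$$
|\nabla^kE_1(0)|\le C_k\rho^{-k},\qquad|\nabla^kE_2(0)|\le C_k\sqrt a\,\rho^{-k}.
$$
Since $\rho\le3\sqrt a$ there, (13) follows. ∎

Let $\mathcal L=DE(0)$. In the direction $(\varphi,b,\sigma)$, the velocity of $\Phi$ is $W=\varphi V+bZ$. The variation of the locally defined function $\hat u\circ\Phi^{-1}$ is
$$
\psi=m\varphi-\langle W,\nabla U\rangle=\varphi-b\,ZU .
$$
The chain rule therefore gives
$$
\begin{aligned}
\mathcal L_1(\varphi,b,\sigma)&=\Delta\psi+F_t(s_a,U)\psi+\sigma F_s(s_a,U)+\langle W,\nabla E_1(0)\rangle,\\
\mathcal L_2(\varphi,b,\sigma)&=\langle\nabla U,\nabla\psi\rangle+\nabla^2U(W,\nabla U).
\end{aligned} \tag{14}
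$$
On any open part of the boundary where $|\nabla U|=1$, we have $\nabla U=-\nu$ and $\langle W,\nu\rangle=\psi$, and $\nabla^2U(\cdot,\nu)$ vanishes on tangent vectors. There
$$
\mathcal L_2=-(\partial_\nu\psi+U_{\nu\nu}\psi). \tag{15}
$$

### 5.4. Uniform invertibility

**Proposition 8.** *For small $a$, the operator $\mathcal L:\mathcal X\to\mathcal Y$ is invertible and $\|\mathcal L^{-1}\|\le C$.*

*Proof.* By (14), the map $\varphi\mapsto\mathcal L(\varphi,0,0)$ differs only by terms of order zero from
$$
\varphi\mapsto(\Delta\varphi-\varphi,\ -|\nabla U|\partial_\nu\varphi).
$$
The latter is an isomorphism from the invariant functions in $C^{2,\alpha}(\overline M_a)$ onto $\mathcal Y$ [GT, §6.7]. The space $\mathcal X$ imposes two linear conditions and adds two parameters. Hence $\mathcal L$ is Fredholm of index zero, and it suffices to prove a uniform lower bound.

Suppose there is none. Then there are $a_n\to0$ and $(\varphi_n,b_n,\sigma_n)$ of norm one with $\|\mathcal L(\varphi_n,b_n,\sigma_n)\|\to0$. We pass to subsequences freely.

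*Step 1: the limit on the ball and the tube.* In this step $D^\pm$ and $u^\pm$ are evaluated at $s_0$. We may assume that $b_n\to b$ and $\sigma_n\to\sigma$, and that $\varphi_n\to\varphi^\pm$ in $C^2$ locally on $\overline D{}^\pm\setminus\Gamma$. The limits satisfy
$$
|\varphi^\pm|\le C\operatorname{dist}(\cdot,\Gamma),\qquad|\nabla\varphi^\pm|\le C.
$$
By (14) and (15), away from $\Gamma$ the functions $\psi^\pm=\varphi^\pm-bZu^\pm$ satisfy
$$
\Delta\psi^\pm+F_t\psi^\pm+\sigma F_s=0\ \text{ in }D^\pm,\qquad\partial_\nu\psi^\pm+u^\pm_{\nu\nu}\psi^\pm=0\ \text{ on }\partial D^\pm .
$$
Let $\dot u^\pm=\partial_su_s^\pm|_{s=s_0}$. Differentiating $(P_s)$ shows that $\dot u^\pm$ solves the same problem with $\sigma=1$. It also shows that $\dot u^\pm=R_\pm'(s_0)$ on $\partial D^\pm$.

So $\psi^\pm-\sigma\dot u^\pm$ has bounded gradient and solves (2) away from $\Gamma$. It is a weak solution of (2) on all of $D^\pm$. Indeed, $\Gamma$ has codimension two, so cutting off a test function within distance $\varepsilon$ of $\Gamma$ produces an error $O(\varepsilon^{-1}\cdot\varepsilon^2)$. By elliptic regularity and (H2), $\psi^\pm=\sigma\dot u^\pm$.

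On $\Gamma$ we have $\varphi^\pm=0$ and $Zu^\pm=\pm1$. Hence
$$
-b=\sigma R_+'(s_0),\qquad b=\sigma R_-'(s_0).
$$
Adding these equations and using (H1) gives $\sigma=0$. Then $b=0$ and $\varphi^\pm=0$.

*Step 2: concentration.* Since $b_n,\sigma_n\to0$ and $\mathcal L$ is uniformly bounded, we have $\|\varphi_n\|_{2,1}\to1$ and $\|\mathcal L(\varphi_n,0,0)\|\to0$. The interior and oblique-derivative Schauder estimates, applied in the uniform charts, give
$$
\|\varphi_n\|_{2,1}\le C\big(\|\mathcal L(\varphi_n,0,0)\|+\sup|\varphi_n|/\rho\big).
$$
So there are points $p_n$ with $|\varphi_n(p_n)|\ge c_0\rho_n$, where $\rho_n=\rho(p_n)$. Step 1 excludes case (O). In the other two cases, the lower order terms of $\mathcal L_1$ disappear after rescaling, by (8) and (13).

*Step 3: case (N).* The functions $\varphi_n(a_nz)/a_n$ converge in $C^2_{\rm loc}(\overline{\mathcal H})$ to a nonzero harmonic function. The limit is even in $y$ and has bounded gradient. It satisfies the boundary condition of Lemma 6, and it inherits the two conditions at $z=0$ from $\mathcal X$. This contradicts Lemma 6.

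*Step 4: case (I).* On the sheet containing $p_n$, the functions $\varphi_n(\rho_nz)/\rho_n$ converge to a nonzero harmonic function $\varphi$ on a half-plane $\{\pm x>0\}$. It is even in $y$ and satisfies $|\varphi|\le C|z|$. Also $\partial_x\varphi=0$ on $\{x=0,\ y\ne0\}$.

Reflect $\varphi$ evenly in $x$ and remove the singularity at the origin. The result is an entire harmonic function bounded by $C|z|$, so it is linear. A linear function that is even in both $x$ and $y$ vanishes. This contradiction completes the proof. ∎

### 5.5. The exact solution

By Lemma 7 and Proposition 8, the map $X\mapsto X-\mathcal L^{-1}E(X)$ is a $\frac12$-contraction on a small ball about $0$ in $\mathcal X$, whose radius is independent of $a$. By (13) it maps this ball into itself for small $a$. So $E$ has a unique zero $(\varphi,b,\sigma)$ in the ball, and
$$
\|\varphi\|_{2,1}+|b|+|\sigma|\le C\sqrt a. \tag{16}
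$$

**Embeddedness.** We must check that the correction does not close the gap between the sheets. Since $\Theta_b$ is a diffeomorphism, it suffices to show that the immersion $\Phi_0$ is injective on $\overline M_a$. Viewing $\Phi_0$ as a map into $\mathbb R^{d+1}$, we get from (16)
$$
|\Phi_0-\mathrm{id}|\le C\sqrt a\,\rho,\qquad|d(\Phi_0-\mathrm{id})|\le C\sqrt a. \tag{17}
$$

Suppose that $\Phi_0(p_n)=\Phi_0(\tilde p_n)$ with $p_n\ne\tilde p_n$, along a sequence $a=a_n\to0$. Since $\rho$ is uniformly Lipschitz on $\mathbb S^d$, (17) gives $|p_n-\tilde p_n|\le C\sqrt a\,\rho_n$.

Consider first cases (O) and (N), and case (I) with both points on the same sheet. The smooth convergence in §5.2 shows that the two points can be joined in $\overline M_a$ by a path of length at most $2|p_n-\tilde p_n|$. Integrating the second bound of (17) along this path gives $|p_n-\tilde p_n|\le C\sqrt a\,|p_n-\tilde p_n|$, which is impossible.

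There remains case (I) with the points on opposite sheets. Their $x$-coordinates then have opposite signs, so the coordinate $z_n=x_n+iy_n$ of $p_n$ satisfies
$$
|x_n|\le C\sqrt a\,|z_n|. \tag{18}
$$

* If $|z_n|\le2\sqrt a$, then (18) gives $|x_n|\le Ca$. But (10) and $U(p_n)\ge0$ give $|x_n|\ge a\log(|z_n|/a)-Ca$. These bounds are incompatible, because $|z_n|/a\to\infty$.
* If $|z_n|\ge2\sqrt a$, then (18) gives $|y_n|\ge|z_n|/2$. By (9),
$$
|x_n|\ge\gamma_a/2+c_0y_n^2\ge\sqrt{c_0\gamma_a/2}\;|z_n|.
$$
This contradicts (18), because $\gamma_a/a\to\infty$.

Thus $\Phi$ is an embedding for small $a$.

**Conclusion.** Put $\Omega_a=\Phi(M_a)$ and $u=\hat u\circ\Phi^{-1}$. Then $\Omega_a$ is a $G$-invariant $C^{2,\alpha}$ domain, and $u\in C^{2,\alpha}(\overline\Omega_a)$ solves $(P_{s_a+\sigma})$.

By the theorem of Kinderlehrer and Nirenberg [KN], a $C^{2,\alpha}$ solution of an elliptic equation with smooth data, satisfying $u=0$ and $|\nabla u|=1$ on a $C^{2,\alpha}$ boundary, has a smooth boundary. The boundary is analytic if the data are analytic. By §5.1, $\overline\Omega_a$ is $C^2$-diffeomorphic to a closed ball, and hence smoothly diffeomorphic to it.

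Hausdorff convergence follows from (16) and (17). In the variable $z/a$, the map $\Phi_0$ tends to the identity in $C^2_{\rm loc}(\overline{\mathcal H})$. The map $\Theta_b$ tends smoothly to the identity on $\mathbb S^d$. Since $\partial\mathcal H$ is curved, the maximal curvature of $\partial\Omega_a$ is at least $c_0/a$.

Finally, $M_a$, $U$, $V$ and $Z$ depend smoothly on $a>0$. Identify nearby domains $M_a$ by a smooth family of equivariant diffeomorphisms that preserve the coordinate $z$ near $z=0$. The implicit function theorem and the uniqueness of the small zero of $E$ show that $(\varphi,b,\sigma)$ is continuous in $a$. Hence $\partial\Omega_a$ is continuous in the $C^2$ topology. This proves Theorem 3, and with it Theorem 1. ∎

## References

[BO] H. Brezis, L. Oswald, *Remarks on sublinear elliptic equations*, Nonlinear Anal. 10 (1986), 55–64.

[BS] A. Bisterzo, S. Sakaguchi, *Non-isoparametric Serrin domains of $\mathbb S^3$ with connected toric boundary*, arXiv:2511.16531.

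[CF] G. Cao-Labora, A. J. Fernández, *A contractible Schiffer counterexample on the half-sphere*, arXiv:2510.05732.

[Ch] S.-S. Chern, *On surfaces of constant mean curvature in a three-dimensional space of constant curvature*, in Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983.

[DPMW] J. Dávila, M. del Pino, M. Musso, M. H. Wheeler, *Overhanging solitary water waves*, arXiv:2409.01182.

[EM] J. M. Espinar, L. Mazet, *Characterization of $f$-extremal disks*, J. Differential Equations 266 (2019), 2052–2077.

[FMW1] M. M. Fall, I. A. Minlend, T. Weth, *Serrin's overdetermined problem on the sphere*, Calc. Var. Partial Differential Equations 57 (2018); arXiv:1612.03717.

[FMW2] M. M. Fall, I. A. Minlend, T. Weth, *The Schiffer problem on the cylinder and on the 2-sphere*, arXiv preprint, 2023.

[FTZ] B. Firester, R. Tsiamis, Z. Zhao, *Singularity models for the Bernoulli free boundary problem from isoparametric hypersurfaces*, arXiv:2609.31617.

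[GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[HHP] L. Hauswirth, F. Hélein, F. Pacard, *On an overdetermined elliptic problem*, Pacific J. Math. 250 (2011), 319–334.

[HKM] C. Hines, J. Kolesar, P. McGrath, *New homogeneous solutions for the one-phase free boundary problem*, arXiv:2509.09409.

[Ki] S. Kitano, *Stable extremal domains on spheres: a complete classification for the first Dirichlet eigenvalue*, arXiv:2612.16056.

[KN] D. Kinderlehrer, L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977), 373–391.

[KP] S. Kumaresan, J. Prajapat, *Serrin's result for hyperbolic space and sphere*, Duke Math. J. 91 (1998), 17–28.

[RSW] D. Ruiz, P. Sicbaldi, J. Wu, *Overdetermined elliptic problems in nontrivial contractible domains of the sphere*, arXiv:2210.10826.

[Se] J. Serrin, *A symmetry problem in potential theory*, Arch. Rational Mech. Anal. 43 (1971), 304–318.

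[Sh] V. E. Shklover, *Schiffer problem and isoparametric hypersurfaces*, Rev. Mat. Iberoam. 16 (2000), 529–569.
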